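\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\hM}{\widehat M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\re}{\operatorname{Re}}

\title{Exponential mixing for the geodesic flow tangent to a transversally conformal foliation by surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

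\begin{document}
\maketitle

\begin{abstract}
Let $\F$ be a smooth transversally conformal foliation of a closed manifold by negatively curved surfaces, without transverse invariant measure. Alvarez and Yang showed that each minimal set carries one physical measure of the foliated geodesic flow. We prove that this measure is exponentially mixing, and that the large circles and horocycles of all its leaves equidistribute exponentially fast, unless one can choose continuously a point at infinity for the leaves of the minimal set. On a three-manifold this exception can only occur for a minimal foliation by planes and cylinders. The flow need not be partially hyperbolic.
\end{abstract}

\section*{Introduction}

When the leaves of a foliation are negatively curved, one can study the way they fill the ambient space by following their geodesics. The time averages of typical geodesics are by now understood for a large class of foliations. In this paper we show that averaging in time is unnecessary, and that equilibrium is reached exponentially fast.

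Throughout, $\F$ is a $C^\infty$ foliation of a closed manifold $M$ with a $C^\infty$ Riemannian metric, and we assume that
\begin{enumerate}
\item the leaves are oriented surfaces of negative, possibly variable, curvature;
\item $\F$ is transversally conformal, of any codimension;
\item $\F$ has no transverse holonomy-invariant measure.
\end{enumerate}
The second condition is automatic in codimension one and for holomorphic foliations of complex surfaces. By a theorem of Ghys \cite[Theorem B]{AY}, every foliation by surfaces satisfying the third condition has a metric satisfying the first.

Let $\pr:\hM\to M$ be the bundle of unit vectors tangent to $\F$ and $G_t$ the \emph{foliated geodesic flow}. Alvarez and Yang \cite{AY} proved that $\F$ has finitely many minimal sets, that above each of them lies one SRB (or physical) measure of $G_t$, and that the basins of these measures cover almost all of $\hM$. This extended the case of constant curvature, obtained by Bonatti, G\'omez-Mont and Mart\'inez \cite{BGM} from the work of Deroin and Kleptsyn \cite{DK}.

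\paragraph{Exponential mixing --} These measures need not be mixing. Consider the weak unstable foliation of the suspension of a hyperbolic automorphism of $\mathbb T^2$, with the Sol metric. Its SRB measure lives on the graph of the suspension vector field, where $G_t$ has a continuous eigenfunction.

Call a minimal set $\mathcal M$ of $\F$ \emph{elementary} if it carries a continuous unit vector field tangent to $\F$ whose lift to the universal cover of each leaf is the gradient of a Busemann function. The example above is elementary. The condition is very restrictive: it forces all leaves of $\mathcal M$ to be planes or cylinders. We write $\|\cdot\|_\theta$ for the $\theta$-H\"older norm on $\hM$, $0<\theta\le1$.

\begin{maintheorem}\label{A}
Let $\mu$ be the SRB measure above a minimal set which is not elementary. For every $\theta$ there are $C,c>0$ such that for all $f_1,f_2$ and $t\ge0$
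$$\left|\int (f_1\circ G_t)\,f_2\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\right|\le Ce^{-ct}\|f_1\|_\theta\|f_2\|_\theta .$$
\end{maintheorem}

\paragraph{Large circles and horocycles --} The proof describes every leaf, not only the typical ones.

\begin{maintheorem}\label{B}
Let $\mathcal N\subset M$ be a compact saturated set containing no elementary minimal set. For every $\theta$ there are $C,c>0$ with the following property. Let $m$ be the normalized angle measure on a fiber $\pr^{-1}(z)$, $z\in\mathcal N$, or the length measure on an unstable arc of length one above $\mathcal N$. Then there is a convex combination $\mu_m$ of the SRB measures above $\mathcal N$ such that for all $f$ and $t\geq0$
$$\left|\int f\circ G_t\,dm-\int f\,d\mu_m\right|\le Ce^{-ct}\|f\|_\theta .$$
\end{maintheorem}

If $\mathcal N=M$, integrating over $z$ shows that the images of the volume of $\hM$ converge exponentially fast.

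\paragraph{Foliations of three-manifolds --} In codimension one a theorem of Duminy rules out most elementary sets.

\begin{maincoro}\label{C}
Suppose that $\dim M=3$ and that $\F$ is co-oriented. Then every SRB measure is exponentially mixing and Theorem \ref{B} holds with $\mathcal N=M$, except possibly when $\F$ is minimal, $T\F$ is a trivial bundle and every leaf is a plane or a cylinder.
\end{maincoro}

We do not decide the elementary case. Besides the Sol example it contains the Fuchsian foliations of \cite[Section 5]{AY}, which do mix exponentially for the metrics considered there. Nor do we treat leaves of higher dimension.

\paragraph{Earlier work and method --} For projective suspensions with the metric lifted from the base, equidistribution of horocycles was proved by Bonatti and G\'omez-Mont \cite{BG} and by Bonatti, Eskin and Wilkinson \cite{BEW}. In that case $G_t$ is an extension of the geodesic flow of the base. In general there is no base, and to our knowledge no rate of mixing was known. Exponential mixing of flows is known for contact Anosov flows \cite{Do1,Li}, for nonuniformly hyperbolic flows with a $C^{1+\alpha}$ stable foliation and a non-integrability condition \cite{AM}, and for smooth mixing Anosov flows in dimension three \cite{TZ}. Here the transverse direction is contracted only on average and is not dominated, so there is no stable foliation across the leaves. The contact form of the leaves does not apply directly either, since $\mu$ may well be carried by the graph of a measurable vector field.

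We follow Dolgopyat's scheme of twisted operators \cite{Do1}, with contraction on average used as in \cite{LP,Do2}. The high frequency estimate has three steps.
\begin{itemize}
\item The temporal distance between nearby leaves is given, to arbitrary order, by a finite-dimensional linear cocycle. Such approximations go back to the templates of Tsujii and Zhang \cite{TZ}. We obtain ours from the Hamilton--Jacobi equation, and minimality allows us to remove its degenerate directions continuously.
\item The resulting Fourier transform is small outside a sparse set of frequencies. Statements of this type are due to Kaufman \cite{Ka} and Tsujii \cite{Ts} for self-similar measures, and Khalil \cite{Kh} introduced them in the study of exponential mixing. We prove the version we need by a martingale argument and a count in the style of Erd\H os and Kahane.
\item The points corresponding to a sparse set have small measure. This is a mean porosity argument (compare \cite{KR}), and the holes come from leaves with two distinguished points at infinity.
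\end{itemize}

\paragraph{Outline of the work --} Section \ref{s1} introduces a random walk along center-unstable leaves. The three steps above occupy Sections \ref{s2}, \ref{s3} and \ref{s4}. The theorems are proved in Section \ref{s5}. The letters $C,c$ denote positive constants which may change from line to line.

\section{Preliminaries}\label{s1}

\subsection{Gibbs $u$-states and the affine action}

Let $\W^u,\W^{cu}$ be the unstable and center-unstable foliations of $G_t$ inside the leaves. We use the following from \cite[Theorems A and D, Section 3]{AY}.

\begin{theorem}[Alvarez--Yang]\label{AYthm}
There are finitely many ergodic Gibbs $u$-states $\mu_i$. They are the SRB measures and their transverse Lyapunov exponents $\lambda^\pitchfork(\mu_i)$ are negative. Their supports $K_i$ are exactly the minimal sets of $\W^{cu}$, and $K_i\mapsto\pr(K_i)$ is a bijection onto the minimal sets of $\F$.
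\end{theorem}

\paragraph{Affine parameters --} We measure lengths of unstable curves after projection to $M$. Their expansion rate at $x\in\hM$ is the curvature $u(x)$ of the horocycle, which is bounded away from $0$ and $\infty$. Unstable curves carry an invariant affine structure \cite{KL}: there are oriented parametrizations $\Phi_x:\R\to W^u(x)$, with $\Phi_x(0)=x$ and unit speed at $0$, for which all the maps $\Phi_y^{-1}G_t\Phi_x$ are affine. The conditional measures of Gibbs $u$-states are proportional to $ds$ in these parameters.

Let $P$ be the affine group, that is $\R^2$ with the product $(s,\sigma)(s',\sigma')=(s+e^{-\sigma}s',\sigma+\sigma')$. Its identity is $o$, and $|p|$ is the distance from $o$ for a left-invariant metric. For $p=(s,\sigma)$ let $\tau(x,p)$ be the time $t$ at which $G_t\Phi_x$ has speed $e^\sigma$ at $s$, and put $xp=G_{\tau(x,p)}\Phi_x(s)$. This is a right action whose orbits are the leaves of $\W^{cu}$, $\tau$ is a cocycle, and
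\begin{equation}\label{aff}
\Phi_{xp}(s')=G_{\tau(x,p)}\Phi_x(s+e^{-\sigma}s').
\end{equation}
The map $p\mapsto\pr(xp)$ identifies $P$, in a uniformly bi-Lipschitz way, with the universal cover of a leaf. There $B_x=\tau(x,\cdot)$ is a Busemann function. Let $(X_1,X_2)$ be the oriented orthonormal frame with $X_1=\nabla B_x$. In the coordinates $(s,t)$, $t=B_x$, we have $X_1=\partial_t$ and $X_2=e^{-\sigma}\partial_s$.

The orbit maps and $\tau$ are smooth in $p$. On compact subsets of $P$ all their derivatives are bounded and $\beta$-H\"older in $x$, for some $\beta\in(0,1)$. The classical proofs of these facts use only the contraction of $\W^u$ in the past and the Lipschitz bound for $G_t$, so they require no domination.

Fix a smooth transverse metric for which the holonomy is conformal, and let $e^{\kappa(x,p)}$ be the dilation of the holonomy from $o$ to $p$. Then $\kappa$ is a cocycle, Lipschitz in $p$. Put $\lambda_i=-\lambda^\pitchfork(\mu_i)/\int u\,d\mu_i$ and $\lambda_0=\min\lambda_i>0$. Since $P$ is amenable, $K_i$ carries a $P$-invariant probability $\nu_i$, whose support is $K_i$. When one index is fixed we write $K,\nu,\lambda$.

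\subsection{A random walk}

Elements of $\cS=[-1,1]\times[1,3]\subset P$ are called \emph{steps}. Let $g_1,g_2,\dots$ be independent steps whose common law has a smooth product density with support $\cS$. Put $p_n=g_1\cdots g_n=(s_n,\sigma_n)$ and $x_n=xp_n$. The limit $s_\infty=\lim s_n$ has a bounded density, and $|s_\infty|<2$.

\begin{lemma}\label{closed}
A nonempty closed set which is invariant under all steps contains some $K_i$.
\end{lemma}

\begin{proof}
Products of steps cover $[-1,1]\times[1,\infty)$. For every $p$, the element $(0,\sigma)p$ belongs to this set when $\sigma$ is large. So if $x$ is in our closed set, the whole $P$-orbit of any limit point of $x(0,\sigma)$, $\sigma\to\infty$, is in it too.
\end{proof}

Say that the integer $j$ is \emph{$(\eta,R)$-regular} for $x\in K$ if $y=x(0,-j)$ satisfies $|\kappa(y,(0,\sigma))+\lambda\sigma|\le\eta\sigma+R$ for $0\le\sigma\le j$.

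\begin{lemma}\label{LD}
\begin{enumerate}
\item For all small $\alpha>0$ and all $x\in\hM$, $\E\,e^{\alpha\kappa(x,p_n)}\le Ce^{-\alpha\lambda_0n/3}$.
\item For every $\eta>0$ there is $R$ such that, for $x$ outside a set of $\nu$-measure $Ce^{-cn}$, all but $n/50$ of the integers in $[0,n]$ are $(\eta,R)$-regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be continuous with $\int h\,d\mu_i\le0$ for all $i$, and $h_T=\frac1T\int_0^Th\circ G_t\,dt$. Time averages of the measures $(\Phi_x)_*ds|_{[-2,2]}$ accumulate only on Gibbs $u$-states, even when $x$ varies with the time. For $T\gg l$, the function $h_T^+$ is bounded by the time average of $h_l^+$ plus $O(l/T)$, and $\int h_l^+d\mu_i\to0$ by Birkhoff's theorem. Hence $h_T^+\circ\Phi_x\to0$ in $L^1([-2,2])$, uniformly in $x$. Apply this to the derivative of $\kappa+\lambda_0\sigma$ along the flow. Using the Lipschitz dependence on time we get
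$$\sup_{0\le\sigma\le l}\big(\kappa(x,(s,\sigma))+\lambda_0\sigma\big)\le o(l)$$
in measure with respect to $s\in[-2,2]$, uniformly in $x$. For $x\in K$ the same holds for $|\kappa+\lambda\sigma|$.

Since $p_n$ is at bounded distance from $(s_\infty,\sigma_n)$ and $n\le\sigma_n\le3n$, there is $n_0$ with $\E\,\kappa(x,p_{n_0})\le-\lambda_0n_0/2$ for all $x$. A Taylor expansion in $\alpha$ and the Markov property give (1).

For (2), take $l$ large with $e^l$ an integer. Cut the curve $\sigma\mapsto x(s,\sigma)$, $s\in[0,1]$, into blocks of length $l$, and call a block bad if $\kappa+\lambda\sigma$ changes by more than $\eta l/2$ across it. This change on the $i$-th block is determined up to $O(1)$ by the $e^l$-adic interval of generation $i$ containing $s$. Given the interval of generation $i-1$, the probability that the change exceeds $\eta l/4$ is at most some $\eps_l$, and $\eps_l\to0$. By Chernoff's bound the proportion of bad blocks in $0\le\sigma\le n$ is at most $2\eps_l$, outside a set of $s$ of measure $Ce^{-cn}$. By the one-sided maximal inequality, all but a proportion $C\eps_l/\eta$ of the blocks start only runs in which bad blocks have frequency at most $\eta/C$. The integers in these blocks are regular with $R=Cl$. We conclude by the $P$-invariance of $\nu$.
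\end{proof}

\subsection{Nearby leaves}

Let $x,x'\in\hM$ be close. As long as the holonomy is defined, the normal disc to $\F$ at $\pr(xp)$ meets the continuation of the plaque of $x'$ at a point $\exp\zeta(p)=\pr(x'\pi(p))$. We call $x'\pi(p)$ the \emph{partner} of $xp$. Let $\varphi(p)$ be the angle between $\pi_*X_1$ and $\nabla B_{x'}$, and put
$$D=B_{x'}\circ\pi-B_x,\qquad d(x,x')=\dist(x,x')+\sup_{|s|\le2}|\varphi(s,0)| .$$
Then $\dist\le d\le C\dist^\beta$, $|D(o)|\le Cd$ and $|dD|\le C(|\varphi|+|\zeta|)$.

The map $\pi$ changes the metric by $O(|\zeta|)$ in the $C^1$ norm, so it sends flow lines to curves of geodesic curvature $O(|\zeta|)$. The Hessian of $B_{x'}$ has eigenvalues $0$ and $u$. Therefore
\begin{equation}\label{ode}
\partial_t\varphi=-u(x'\pi(p))\sin\varphi+O(|\zeta|).
\end{equation}
Follow a sequence of steps from $x$, and let $x_k'$ be the partner of $x_k$. Let $d_k$, $\zeta_k$, $\varphi_k$ be the values of $d$, $|\zeta(o)|$ and $\sup_{|s|\le2}|\varphi(s,0)|$ for the pair $(x_k,x_k')$. The curve $[-2,2]\times\{0\}$ based at $x_{k+1}$ lies on the flow lines issuing from the one based at $x_k$. So there is $\gamma_0>0$ such that, as long as $d_k\le\delta_0$,
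\begin{equation}\label{rec}
\zeta_{k+1}\le e^{\kappa(x_k,g_{k+1})+\lambda_0/10}\zeta_k,\qquad \varphi_{k+1}\le e^{-\gamma_0}\varphi_k+C\zeta_k,\qquad d_{k+1}\le C(\zeta_{k+1}+\varphi_{k+1}),
\end{equation}
where $\delta_0$ is a small fixed constant. Moreover $|D(p_{k+1})-D(p_k)|\le Cd_k$.

\begin{lemma}\label{coupling}
For small $\alpha>0$ there are $\vartheta<1$ and $\gamma_1>0$ such that the following holds when $d=d(x,x')\le\delta_0$. Let $\mathcal A_k$ be the event that $d_i\le\delta_0$ for all $i\le k$.
\begin{enumerate}
\item $\E[d_k^\alpha;\mathcal A_k]\le C\vartheta^kd^\alpha$.
\item Outside an event of probability $Cd^\alpha$, all the $\mathcal A_k$ hold and $(\pi(p_k))_{k\ge1}$ coincides with a copy of the random walk.
\item Outside an event of probability $Cd^{\alpha/2}$ we have $d_k\le d^{1/2}e^{-\gamma_1k}$ for all $k$. The \emph{temporal distance} $\Delta(x,x')=\lim D(p_k)$ then exists, and $|\Delta-D(p_k)|\le Cd^{1/2}e^{-\gamma_1k}$.
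\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from \eqref{rec} and Lemma \ref{LD}(1). Item (3), and the bound for the failure of some $\mathcal A_k$, follow by Markov's inequality. The map $\pi$ of the pair $(x_k,x_k')$ is $Cd_k^\beta$-close to the identity in $C^1$ near $\cS$. So it changes the law of a step by at most $Cd_k^\beta$ in total variation. We couple step by step and sum over $k$, using (1) with $\alpha\le\beta$.
\end{proof}

\section{A linear model for the temporal distance}\label{s2}

\subsection{Contracting bundles}

Fix $K$. A \emph{$P$-bundle} is a continuous Euclidean vector bundle $E$ over $K$, of finite rank, with a continuous linear cocycle $A(x,p):E_x\to E_{xp}$. It is \emph{contracting} if it has a filtration by continuous invariant subbundles such that, for a suitable metric on each successive quotient, $A(x,p)$ acts there as a similarity of ratio
$$e^{k_1\kappa(x,p)-k_2\sigma},\qquad k_1,k_2\in\mathbb Z_{\ge0},\quad(k_1,k_2)\ne(0,0).$$
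Sums and tensor products of contracting bundles are contracting. Write $A_n=A(x,p_n)$. In a continuous splitting $A_n$ is block triangular. Each block is a sum of polynomially many products of diagonal terms, separated by boundedly many off-diagonal steps. So Lemma \ref{LD}(1) and the Markov property give $\alpha>0$ and $\vartheta<1$, depending on $E$, with
\begin{equation}\label{mom}
\E\|A_n\|^{2\alpha}\le C\vartheta^{2n}.
\end{equation}

\begin{lemma}\label{sub}
Let $Z\subset E$ be a closed set whose fibers are linear subspaces and which is mapped into itself by all steps. Then $Z$ is a continuous $P$-invariant subbundle. If $E$ is contracting, so is $E/Z$.
\end{lemma}

\begin{proof}
The set where $\dim Z_x$ is maximal is closed and invariant under steps, so it equals $K$ by Lemma \ref{closed}. A closed family of constant dimension is continuous. It is $P$-invariant because the steps generate $P$. The same applies to the intersections of $Z$ with the members of the filtration. So the successive quotients of $E/Z$ are quotients of those of $E$ by continuous invariant subbundles.
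\end{proof}

A \emph{family of functions} is a $P$-bundle with a continuous linear form $e$ such that the functions $w[p]=e(A(x,p)w)$ are smooth on $P$, and all their derivatives at $o$ depend continuously on $(x,w)$. By the cocycle property, the derivatives of order $j$ at $p$ are bounded by $C_je^{C|p|}\|w\|$, with $C$ independent of $j$. A family $\cE$ is \emph{admissible} if it has an invariant section $\mathbf 1$ representing the constant $1$, and $\cE/\R\mathbf1$ is contracting.

\subsection{Approximate solutions of the Hamilton--Jacobi equation}

\begin{proposition}\label{approx}
Put $\beta_1=\beta/3$. For every $n$ there are an admissible family $\cE$ and $c>0$ with the following property. For $x,x'\in K$ with $d=d(x,x')$ small there is $w(x,x')\in\cE_x$, depending measurably on the pair, such that $\|w(x,x')\|\le Cd^{\beta_1}$ and
$$|D(p)-w(x,x')[p]|\le d^{\,n}\qquad\text{for }|p|\le c\log(1/d).$$
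\end{proposition}

\begin{proof}
We call a set $\{|p|\le c\log(1/d)\}$ a \emph{large ball}, and we decrease $c$ finitely many times. Every $p$ is a product $(0,\sigma')(s,0)(0,\sigma'')$ with $|s|\le1$ and $|\sigma'|,|\sigma''|\le C|p|$. By \eqref{ode} and the H\"older continuity of the action, $|\zeta|+|\varphi|\le Ce^{C|p|}d^\beta$. So $|\zeta|$, $|dD|$ and $|D|$ are at most $d^{\beta/2}$ on a large ball.

We shall use interpolation in the following form. Suppose that a function is $O(d^{\,n})$ on a large ball and that its derivatives of each order $j$ are at most $C_jd^{-C}$. Then each derivative is $O(d^{\,n-\eps})$ on a smaller large ball, for any $\eps>0$. All derivatives of $D$ are bounded, so they are $O(d^{\beta_1})$.

The statement holds for $n=\beta_1$ with $w=0$. We assume it for $n$, with the family $\cE$, and prove it for $n+\beta_1/2$. Put $\eps=\beta_1/20$.

\emph{The source term.} The pull-back by $\pi$ of the metric of the neighboring leaf is a smooth function of the point and of $\zeta$. Write its dual in the frame $(X_1,X_2)$ as $\delta_{ij}+a_{ij}(\zeta)$, with $a_{ij}(0)=0$. The equation $|\nabla B_{x'}|=1$ becomes
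\begin{equation}\label{HJ}
2X_1D=-|dD|^2-\sum_{i,j}a_{ij}(\zeta)(\delta_{i1}+X_iD)(\delta_{j1}+X_jD).
\end{equation}
Let $J$ be the dual of the bundle of jets, of order $>n+2$, of functions on the normal discs vanishing at their centers. The holonomy makes $J$ a $P$-bundle. It is contracting by conformality, because its successive quotients are symmetric powers of the normal bundle. Evaluation of Taylor polynomials at $\zeta(o)$ is a vector of $J_x$ of norm $O(d)$. Pairing its transport with the jets of $a_{ij}$ gives functions of a family, which approximate $a_{ij}(\zeta(p))$ within $d^{\,n+1}$ on a large ball.

Substitute these functions for $a_{ij}$, and $X_iw[\cdot]$ for $X_iD$, in the right side of \eqref{HJ}. The latter depend only on the class of $w$ in $E=\cE/\R\mathbf 1$. Half of the result is a function $v[\cdot]$ of a family carried by the contracting bundle
$$E'=E^{\otimes2}\oplus J\oplus(J\otimes E)\oplus(J\otimes E^{\otimes2}),$$
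and $\|v\|\le Cd^{\beta_1}$. In that right side each $X_iD$ is multiplied by a factor which is $O(d^{\beta_1})$. By interpolation,
\begin{equation}\label{src}
X_1D-v[\cdot]\ \text{ and all its derivatives are }O(d^{\,n+\beta_1-2\eps})\text{ on a large ball.}
\end{equation}

\emph{Integration.} We work in the coordinates $(s,t)$. Since $\partial_s=e^\sigma X_2$, we have $|\partial_s^{k+1}v[p]|\le C_ke^{(k+1)\sigma+C|p|}\|v\|$. For large $k$ this is integrable as $t\to-\infty$. Define
$$\cE'_x=\{(v,f):\ v\in E'_x,\ \ \partial_tf=v[\cdot],\ \ \partial_s^{k+1}f\to0\text{ as }t\to-\infty\}.$$
For such a pair $\partial_s^{k+1}f=\int_{-\infty}^t\partial_s^{k+1}v[\cdot]\,dt$. So $(v,f)$ is freely determined by $v$ and by the Taylor polynomial of degree $k$ of $f(\cdot,0)$ at $0$, and $f$ depends continuously on these data and on $x$ in the $C^\infty$ topology. The defining conditions are invariant under a change of base point, which is affine in $s$. Thus $\cE'$ is a family of functions. It is an extension of $E'$ by the polynomials in $s$ of degree at most $k$, whose successive quotients have ratios $e^{-j\sigma}$, $0\le j\le k$. So $\cE'$ is admissible.

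Let $w'=(v,f)$, where $f(\cdot,0)$ has the same Taylor polynomial as $D(\cdot,0)$. Then $\|w'\|\le Cd^{\beta_1}$. Put $t_1=c_1\log(1/d)$ and consider the region $|s|\le d^{-c_2}$, $-t_1\le t\le c_2\log(1/d)$. We choose $c_1$, $k$ and $c_2$ in this order.

First, $c_1$ is so small that the region lies in the ball of \eqref{src} for all small $c_2$. Next, note that on the line $t=-t_1$ both $\partial_s^{k+1}D$ and $\partial_s^{k+1}f$ are at most $C_kd^{-C(k+1)c_2}e^{-(c(k+1)-C)t_1}$. We take $k$ so large that the last factor is at most $d^{\,n+1}$. Finally we take $c_2$ so small that every loss of the form $d^{-C(k+1)c_2}$ is at most $d^{-\eps}$.

Integrating \eqref{src} from $-t_1$ to $0$ gives $\partial_s^{k+1}(D-f)(s,0)=O(d^{\,n+\beta_1-4\eps})$. Taylor's formula in $s$, followed by integration of \eqref{src} in $t$, gives $D-f=O(d^{\,n+\beta_1-6\eps})$ on the region. The region contains a large ball, which completes the induction.
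\end{proof}

\subsection{The model}

Given a $P$-bundle $Y$ and linear forms $\psi(x,g)$ on $Y_x$, continuous in $(x,g)\in K\times\cS$, put
$$\Psi_k(v)=\sum_{i<k}\psi(x_i,g_{i+1})A_iv,\qquad\Psi=\lim\Psi_k .$$
If $Y$ is contracting, the limit exists almost surely and $\E\|\Psi\|^\alpha\le C$, by \eqref{mom}. We write $\Psi'$ for an independent copy of $\Psi$.

\begin{proposition}\label{model}
For every $N$ there are a contracting bundle $Y$, forms $\psi$, and vectors $v(x,x')\in Y_x$ defined for close $x,x'\in K$, with $\|v(x,x')\|\le C\dist(x,x')^c$. They have the following properties, where all the pairs involved are at distance at most $r$.
\begin{enumerate}
\item There is $c_0>0$ such that $|\Psi(v)-\Psi'(v)|\ge c_0\|v\|$ with probability at least $c_0$, for all $v\in Y$.
\item If $p$ is bounded and $y'$ lies on the center-unstable plaque of the partner of $xp$, then $v(xp,y')=A(x,p)v(x,x')+O(r^N)$.
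\item Outside an event of probability $Cr^c$, $\Delta(x,x')=\ell+\Psi(v(x,x'))+O(r^N)$, where $\ell=\ell(x,x')$ is not random.
\item Each of $\|v(x',x'')\|$ and $\|v(x,x'')-v(x,x')\|$ is at most $C$ times the other plus $O(r^N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition \ref{approx} with $n$ so large that $\beta(n/2-1)\ge N$. By Lemma \ref{sub} we may divide $\cE$ by the vectors which represent the zero function. By compactness, $\|w\|$ is then comparable to the supremum of $|w[\cdot]|$ on a fixed ball. In the situation of (2), the function $D$ of the pair $(xp,y')$ differs from $D(p\,\cdot)$ by a constant. Hence
\begin{equation}\label{equiv}
w(xp,y')=A(x,p)w(x,x')+\text{const}\cdot\mathbf1+O(d^{\,n}),
\end{equation}
where $d$ bounds the $d$-distances of both pairs. The constant is $-D(p)$ if $y'$ is the partner.

For $w\in\cE_x$ let $I_x(w)=\lim w[p_k]$. The increments of this sequence are bounded by $C\|A_kw\|_{\cE/\R\mathbf1}$. So by \eqref{mom} the limit exists almost surely, $\E\|I_x\|^\alpha\le C$, and $I_x(w)$ is continuous in probability in $(x,w)$. Let
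$$Z_x=\{w\in\cE_x:\ I_x(w)\text{ is almost surely constant}\}.$$
This set is closed and contains $\mathbf1$. Conditioning on $g_1$ shows that it is invariant under almost every step, hence under all steps. By Lemma \ref{sub} it is a continuous invariant subbundle, and $Y=\cE/Z$ is contracting.

Extend the form $I|_Z$ to a continuous linear form $\ell$ on $\cE$. The form $\psi(x,g)=\ell\circ A(x,g)-\ell$ vanishes on $Z$, so it descends to $Y$. Since $\ell-e$ vanishes on $\mathbf 1$, summation gives
$$I_x(w)=\ell(w)+\Psi(w\bmod Z).$$
So $\Psi(v)$ is not almost surely constant when $v\ne0$. Continuity in probability and compactness of the unit sphere bundle give (1). Let $v(x,x')$ be the class of $w(x,x')$. Then (2) follows from \eqref{equiv}.

For (3), put $d=d(x,x')$, $w_0=w(x,x')$ and $w_k=w(x_k,x_k')+D(p_k)\mathbf1$ for $k\geq1$. Let $I^k$ be the functional $I_{x_k}$ built from the steps after time $k$. Outside an event of probability $Cd^c$, Lemma \ref{coupling}(3) holds and $\|I^k\|\le d^{-1}e^{\beta_1\gamma_1k/2}$ for all $k$. Then $I^k(w_k)\to\Delta(x,x')$. By \eqref{equiv},
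$$I^{k+1}(w_{k+1})-I^k(w_k)=O(\|I^{k+1}\|d_k^{\,n}).$$
Summing, $\Delta(x,x')=I_x(w_0)+O(d^{\,n/2-1})$, and $d\le Cr^\beta$.

For (4), couple the walk from $x'$ with the partners of the walk from $x$, by Lemma \ref{coupling}(2). Projecting $\pr(x_k)$ to the leaf of $x''$ directly, or through the leaf of $x'$, gives two points of one plaque whose distance tends to $0$. Busemann functions are $1$-Lipschitz, so $\Delta(x',x'')=\Delta(x,x'')-\Delta(x,x')$ outside an event of probability $Cr^c$. By (3), the variables $\Psi(v(x',x''))$ and $\Psi(v(x,x'')-v(x,x'))$ then differ by a constant plus $O(r^N)$, outside such an event. Take two independent copies. Apply (1) to one of the variables, and the bound $\E\|\Psi\|^\alpha\le C$ to the other.
\end{proof}

We write $\rho(x,x')=\|v(x,x')\|$.

\section{Large Fourier coefficients are sparse}\label{s3}

Let $\Gamma_x(v)=\E\,e^{i\Psi(v)}$ for $v\in Y_x$. By Proposition \ref{model}(1) and the moment bound, with probability at least $c_0/2$ the ratio $|\Psi(v)-\Psi'(v)|/\|v\|$ lies in a fixed interval $[c_0,C]$. Since $|\Gamma_x(v)|^2=\E\cos(\Psi(v)-\Psi'(v))$, we may rescale the norm of $Y$ so that
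\begin{equation}\label{nondeg}
|\Gamma_x(v)|\le1-c\|v\|^2\qquad\text{for }\|v\|\le1.
\end{equation}

\begin{proposition}\label{flat}
For every $\delta>0$ there is $\eps>0$ such that the following holds for large $b$. For all $x\in K$ and all random variables $W$ with $|W|\le1$, the set
$$\{v\in Y_x:\ \|v\|\le b,\ |\E[We^{i\Psi(v)}]|\ge b^{-\eps}\}$$
has no $1$-separated subset with more than $b^\delta$ elements.
\end{proposition}

\begin{proof}
We first treat $W=1$. Let $Q$ be the Markov operator of the chain $(x_k,A_kv)$ on $Y$, and let $h=|\Gamma|^2$. The martingale $M_k=e^{i\Psi_k(v)}\Gamma_{x_k}(A_kv)$ converges to $e^{i\Psi(v)}$, and $\E|M_k|^2=Q^kh(x,v)$. So $Q^kh$ increases to $1$. With $\vartheta$ as in \eqref{mom}, put
$$H=\sum_{k\ge0}\vartheta^kQ^kh .$$
Then $h\le H\le QH\le C$ and $H>0$. Given a small $\eta>0$, call $(x,v)$ \emph{good} if $QH\le(1+\eta)H$ at that point, and \emph{bad} otherwise.

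\emph{Good vectors cannot be at an intermediate distance.} At a good point $H=h+\vartheta QH$ gives $H\le Ch$, so $\Gamma_x(v)\ne0$. Since $QH-H=\sum\vartheta^k(Q^{k+1}h-Q^kh)$ has nonnegative terms,
$$\E|M_k-M_0|^2=Q^kh-h\le C\eta\,\vartheta^{-k}|\Gamma_x(v)|^2 .$$
For $\|v'\|\le1$, telescoping and the martingale property give
$$\Gamma_x(v+v')-\Gamma_x(v)\Gamma_x(v')=\sum_{k\ge1}\E\Big[(M_k-M_0)\big(e^{i\Psi_k(v')}-e^{i\Psi_{k-1}(v')}\big)\Big].$$
The last factor is at most $C\|A_{k-1}\|^\alpha$, so its $L^2$ norm is at most $C\vartheta^k$. By Cauchy--Schwarz the sum is at most $C\sqrt\eta\,|\Gamma_x(v)|$.

If $v+v'$ is good too, the same holds with $(v+v',-v')$ in place of $(v,v')$. Multiplying the two resulting inequalities gives $|\Gamma_x(v')|\ge1-C\sqrt\eta$. Let $\Lambda\ge2$ bound $\|A(x,g)^{-1}\|$ over all steps. By \eqref{nondeg}, for small $\eta$,
\begin{equation}\label{gap}
\text{two good vectors of }Y_x\text{ at distance at most }1\text{ are at distance at most }1/\Lambda .
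\end{equation}

\emph{Counting along a path.} Choose $n=\lceil C_1\log b\rceil$, with $C_1$ independent of $\eta$, so that $\|A_n\|\le(2\Lambda b)^{-1}$ outside an event of probability $1/b$. Say that a path \emph{suits} $v$ if this bound holds and $(x_k,A_kv)$ is bad for at most $\eta n$ times $k<n$.

Fix a path. Color each $Y_{x_k}$ periodically with $C_2=C_2(\Lambda,\dim Y)$ colors, so that two points of the same color at distance at most $1$ are at distance at most $1/\Lambda$. For each $v$ with $\|v\|\le b$ which the path suits, record the bad times and the colors of $A_kv$ at these times. Suppose that $v,\tilde v$ have the same record. We have $\|A_n(v-\tilde v)\|\le1/\Lambda$. If $\|A_{k+1}(v-\tilde v)\|\le1/\Lambda$ then $\|A_k(v-\tilde v)\|\le1$, and this improves to $1/\Lambda$ by \eqref{gap} or by the coloring. So $\|v-\tilde v\|<1$. A path therefore suits at most $\sum_{i\le\eta n}\binom niC_2^i$ elements of a $1$-separated set. We fix $\eta$ so that this is at most $b^{\delta/2}$.

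\emph{Averaging over paths.} We have $H\le(1+\eta\mathbf1_{\rm bad})^{-1}QH$. Iterating, $h(x,v)\le C\,\E(1+\eta)^{-\#}$, where $\#$ is the number of bad times $k<n$. Let $\eps$ be so small that $(1+\eta)^{-\eta n}\le b^{-3\eps}$ and $3\eps<\min(1,\delta/2)$. If $|\Gamma_x(v)|\ge b^{-\eps}$, the path suits $v$ with probability at least $cb^{-2\eps}$. Summing over a $1$-separated set of such vectors bounds its cardinality by $Cb^{\delta/2+2\eps}\le b^\delta$.

\emph{General $W$.} Let $v_1,\dots,v_m$ be $1$-separated points of the set in the statement. Sum the integrals $\E[We^{i\Psi(v_j)}]$ with suitable unimodular coefficients and apply Cauchy--Schwarz. This gives $m^2b^{-2\eps}\le\sum_{j,l}|\Gamma_x(v_j-v_l)|$. If $\eps$ is small, the case $W=1$ shows that for each $j$ at most $(2b)^{\delta/2}$ terms exceed $b^{-3\eps}$. Hence $m\le2(2b)^{\delta/2}b^{2\eps}\le b^\delta$.
\end{proof}

\section{Sets on which the temporal distance is flat}\label{s4}

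In this section $\pr(K)$ is not elementary. Put
$$\gamma=\tfrac13\min(\lambda,\gamma_0),\qquad M_0=25/\gamma,\qquad M_1=3M_0/\beta,\qquad N=4M_1,$$
and let $Y$ be given by Proposition \ref{model} for this $N$. Choose an interval $[\chi-2\eps_0,\chi]\subset(1,2)$ containing no number $k_1\lambda+k_2$ with $k_1,k_2\in\mathbb Z_{\ge0}$. Then fix $\eta\le\lambda/10$ so small that the sum of $2k_1\eta$ over the successive quotients of $Y$ is less than $\eps_0$.

\begin{proposition}\label{small}
There is $c>0$ such that the following holds for small $r$. If $B\subset K$ is a Borel set and $\rho(x,x')\le r^{M_1}$ for all $x,x'\in B$ with $\dist(x,x')\le r$, then $\nu(B)\le r^c$.
\end{proposition}

\subsection{Twins}

Two close points of $K$ are \emph{twins} if they lie above the same plaque of $\F$ but on different center-unstable plaques.

\begin{lemma}\label{twins}
Every open subset of $K$ contains twins. For twins $y,y'$ the limit $\Delta^*(s)=\lim_{t\to\infty}D(s,t)$ is a $C^1$ function whose derivative does not vanish on $[-3,3]$.
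\end{lemma}

\begin{proof}
If $\pr|_K$ were injective, its inverse would be a vector field making $\pr(K)$ elementary. So $K$ contains distinct vectors $x,x'$ with the same base point. On the universal cover of the leaf, $\nabla B_x$ and $\nabla B_{x'}$ issue from distinct points at infinity, so they are nowhere equal. Choose a flow line of $B_x$ on which they are not opposite. By \eqref{ode} their angle tends to $0$ along this line, hence also at bounded distance from it. If $y$ is a limit point of the line, there are thus twins arbitrarily close to every point of $yP$. This orbit is dense in $K$.

For twins $\zeta=0$ and $\partial_sD=\pm e^\sigma\sin\varphi$. By \eqref{ode}, $\partial_t\log|e^\sigma\sin\varphi|=u-u'\cos\varphi$, where $u,u'$ are the curvatures of the two horocycles. This is $O(|\varphi|^\beta)$, and $\varphi$ decays exponentially. So $\partial_sD$ converges uniformly on $[-3,3]$ to a function without zeros.
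\end{proof}

\subsection{Coding the past}

Cover $K$ by finitely many boxes $\{tp:t\in K\cap\Sigma,\ p\in V\}$, where the $\Sigma$ are small disjoint smooth discs transverse to $\W^{cu}$ and $V$ is a small neighborhood of $o$. Let $T$ be the union of the sets $K\cap\Sigma$. Let $T_0\subset T$ be compact and such that the boxes based on its interior still cover $K$. As $ds\,d\sigma$ is the right Haar measure, $\nu=m\otimes ds\,d\sigma$ in each box, for a finite measure $m$ of full support on $T$. A holonomy map $h(t)=t(s(t),\sigma(t))$ of $\W^{cu}$ satisfies $dm(ht)=e^{-\sigma(t)}dm(t)$.

Choose finitely many Lipschitz functions $\omega_a\ge0$ on $T$ with $\sum\omega_a\le1$, and with equality on $T_0$. Choose holonomy maps $h_a(t)=tq_a(t)$ defined near the compact support of $\omega_a$, with values in $T_0$, where $q_a$ is H\"older and close to $(0,-2)$. Thus $q_a(t)^{-1}$ is a step. We take the supports and their images of $d$-diameter much smaller than $\delta_0$.

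For $x\in T$ and a word $w=a_0\dots a_{j-1}$ put $x^0=x$ and $x^{i+1}=h_{a_i}(x^i)$. Define
$$dm_w(x)=\prod_{i<j}\omega_{a_i}(x^i)\,dm(x),$$
and let $C_w$ be the set where this density is positive. The $m_w$ define a finite measure $\mathbf m$ on pairs formed by a point and an infinite word. Its first marginal lies between $m|_{T_0}$ and $m$.

The points $x^j,x^{j-1},\dots,x^0$ form a path of steps. Let $\kappa_l,\sigma_l$ be the values of $\kappa,\sigma$ accumulated over its first $l$ steps. Say that $j$ is a \emph{good time} for $(x,w)$ if
\begin{equation}\label{good}
|\kappa_l+\lambda\sigma_l|\le\eta\sigma_l+R\quad(l\le j),\qquad\omega_{a_i}(x^i)\ge e^{-R-\gamma(j-i)/2}\quad(i<j).
\end{equation}

\begin{lemma}\label{many}
If $R$ is large then, outside a set of $\mathbf m$-measure $Ce^{-cn}$, at least $n/2$ of the times $j\in[n,2n]$ are good.
\end{lemma}

\begin{proof}
The group law shows that the $x^i$ stay at bounded distance in $P$ from the curve $x(0,-\sigma)$, $\sigma\geq0$, and advance along it by about $2$ at each step. Moving $x$ inside its box changes regularity constants by a bounded amount, so Lemma \ref{LD}(2) holds for $m$ as well. Applied on $[0,5n]$, it shows that the first condition fails for at most $n/10$ times, outside a set of measure $Ce^{-cn}$.

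Let $\xi_i=-\log\omega_{a_i}(x^i)$. Given $x$ and the previous letters, $\xi_i>t$ has probability at most $Ce^{-t}$. The index $i$ violates the second condition for at most $2(\xi_i-R)^+/\gamma$ values of $j$. The conditional expectation of $e^{(\xi_i-R)^+/2}$ is at most $1+Ce^{-R}$. So for large $R$ the second condition fails for at most $n/10$ times, outside a set of measure $Ce^{-cn}$.
\end{proof}

We fix such an $R$. Balls are now taken in $T$.

\begin{lemma}\label{cyl}
There is $\delta>0$ such that, if $j$ is good for $(x,w)$, then:
\begin{enumerate}
\item $\dist(x^i,x'^i)\le Ce^{-\gamma(j-i)}$ for all $x'\in C_w$ and $i\le j$;
\item every point of $B(x^j,\delta)$ is of the form $x'^j$ with $x'\in C_w$, and $m_w\{x':x'^j\in O\}\ge c\,m(O)\,m_w(C_w)$ for all Borel sets $O\subset B(x^j,\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{rec} and \eqref{good}, partners along the path $x^j,\dots,x^0$ satisfy $d_l\le Ce^{-\gamma l}d_0$ as long as they remain $\delta_0$-close. The corresponding plaque meets $T$ within $Cd_l$ of $x^{j-l}$. For $x'\in C_w$ the closeness holds by the choice of the supports, which gives (1). For a point of $B(x^j,\delta)$ it holds by induction, and the distances are at most $Ce^{-\gamma l}\delta^\beta$.

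In the variable $x'^j$, the density of $m_w$ is the product of $\prod\omega_{a_i}(x'^i)$ and of the Jacobians of the maps $h_{a_i}^{-1}$. The Jacobians have bounded distortion on $C_w$, by (1) and H\"older continuity. By \eqref{good}, $\sum_i\dist(x^i,x'^i)/\omega_{a_i}(x^i)$ is bounded on $C_w$, and is $O(\delta^\beta)$ on the ball. So the density is at most $C$ times its value at $x$ everywhere, and at least $c$ times this value on the ball, if $\delta$ is small.
\end{proof}

\subsection{Holes}

\begin{lemma}\label{hole}
There is $\delta_1\in(0,\delta/4)$ such that the following holds. If $j$ is large and good for $(x,w)$, there is $y\in B(x^j,\delta/2)$ such that $\rho(x,x')>e^{-6j}$ for every $x'\in C_w$ with $x'^j\in B(y,2\delta_1)$.
\end{lemma}

\begin{proof}
Call $x'\in C_w$ \emph{flat} if $\rho(x,x')\le e^{-6j}$, and put $v_l=v(x^{j-l},x'^{j-l})$. We first show that for flat $x'$
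\begin{equation}\label{fast}
\|v_l\|\le Ce^{-(\chi-\eps_0)\sigma_l}\qquad(0\le l\le j).
\end{equation}
We have $l\le\sigma_l\le3l$ and $\gamma N\ge6$. By Proposition \ref{model}(2) and Lemma \ref{cyl}(1), $v_l$ follows the cocycle up to errors $O(e^{-\chi\sigma_l})$. Also $\|v_0\|\le C$ and $\|v_j\|\le e^{-\chi\sigma_j}$.

Split $Y$ continuously along its filtration and treat the components in turn, starting with the top quotient. Each component evolves by similarities, with a forcing term coming from the errors and from the components already treated. Suppose that this term is $O(e^{-\chi'\sigma_l})$ with $\chi-\eps_0\le\chi'\le\chi$. Let $\lambda'=k_1\lambda+k_2$ be the rate of the component. By \eqref{good}, the ratio of the similarity from time $k$ to time $l$ is at most
$$Ce^{-\lambda'(\sigma_l-\sigma_k)+2k_1\eta\max(\sigma_k,\sigma_l)},$$
whichever of $k,l$ is larger. If $\lambda'>\chi$ we solve forwards from time $0$. Otherwise $\lambda'<\chi-2\eps_0$, and we solve backwards from time $j$. In both cases a geometric sum bounds the component by $Ce^{-(\chi'-2k_1\eta)\sigma_l}$. By the choice of $\eta$ the total loss is less than $\eps_0$, which proves \eqref{fast}.

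By Lemma \ref{twins} and compactness there is a finite collection of twins in $T$ such that each ball of radius $\delta/2$ centered in $T_0$ contains one of these pairs. Let $y,\tilde y$ be such a pair in $B(x^j,\delta/2)$, and let $y_l,\tilde y_l$ be their images after $l$ steps of the path. The steps of $y_l$ differ from those of the path by a small summable amount. So $y_l=y(s',\sigma')$ with $|s'|\le2$ and $|\sigma'-\sigma_l|$ small, and
$$\Delta(y_l,\tilde y_l)=\Delta^*(s'+e^{-\sigma'}s_\infty)+\text{const}.$$
By Lemma \ref{twins}, two independent samples of this variable differ by at least $ce^{-\sigma_l}$ with probability at least $3/4$. Proposition \ref{model}(3) and the moment bound for $\Psi$ then give, for large $l$,
\begin{equation}\label{slow}
\rho(y_l,\tilde y_l)\ge ce^{-\sigma_l}-Ce^{-\gamma Nl}.
\end{equation}

Suppose that both $B(y,2\delta_1)$ and $B(\tilde y,2\delta_1)$ contain $x'^j$ for some flat $x'$. By \eqref{fast} and Proposition \ref{model}(4),
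$$\rho(y_l,\tilde y_l)\le Ce^{-(\chi-\eps_0)\sigma_l}+Ce^{-\gamma Nl}+C_l\,\delta_1^{\,c_l}.$$
Since $\chi-\eps_0>1$, this contradicts \eqref{slow} if we fix $l$ large and then $\delta_1$ small. These choices do not depend on $x,w,j$. So one of $y,\tilde y$ has the required property.
\end{proof}

\paragraph{Proof of Proposition \ref{small} --} Let $r_1=r^{2/\beta}$ and, for $p\in V$, let $B_p=\{t\in T_0:tp\in B\}$. If $t,t'\in B_p$ are at distance at most $r_1$, then $\dist(tp,t'p)\le r$. By Proposition \ref{model}(2), $\rho(t,t')\le Cr^{M_1}\le r_1^{M_0}$. By Fubini's theorem it suffices to show that $m(B_p)\le r_1^c$. Let $n=\lceil(2/\gamma)\log(1/r_1)\rceil$, so that $Ce^{-\gamma n}\le r_1$ and $r_1^{M_0}\le e^{-12n}$.

Choose $l_1$ with $Ce^{-\gamma l_1}<\delta_1$, where $C$ is the constant of Lemma \ref{cyl}(1). We go through the words $w$ of length $j=n,\dots,2n$, by increasing length. Suppose that $j$ is good for $(x,w)$ for some $x\in B_p\cap C_w$, and that no hole was made at a prefix of $w$ of length greater than $j-l_1$. Then we take $y$ from Lemma \ref{hole} and make the \emph{hole}
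$$\mathcal H_w=\{x'\in C_w:\ x'^j\in B(y,\delta_1)\}.$$
By Lemma \ref{cyl}(2) we have $m_w(\mathcal H_w)\ge c_1m_w(C_w)$, with a uniform $c_1\in(0,1)$.

By Lemma \ref{cyl}(1), every $x'\in B_p\cap C_w$ is within $r_1$ of $x$, so $\rho(x,x')\le e^{-12n}\le e^{-6j}$. Hence $x'^j\notin B(y,2\delta_1)$. In particular $B_p$ meets no hole. Moreover $\mathcal H_w$ is disjoint from the holes made at prefixes of $w$. Indeed, at the length $i\le j-l_1$ of such a prefix, $x^i$ is outside the doubled ball of that hole, and $x'^i$ is within $\delta_1$ of $x^i$ for all $x'\in C_w$.

Let $k(w)$ be the number of holes made at $w$ and its prefixes, and let $S_w$ be the $m_w$-measure of the complement of these holes. Each new hole removes at least a proportion $c_1$ of the remaining mass. Hence
$$\sum_{|w|=j}(1-c_1)^{-k(w)}S_w$$
is nonincreasing in $j$, and so bounded. If $x\in B_p$ and $(x,w)$ has $n/2$ good times in $[n,2n]$, then $k(w)\ge n/(2l_1)$. Together with Lemma \ref{many}, this gives $m(B_p)\le C(1-c_1)^{n/(2l_1)}+Ce^{-cn}$. \qed

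\section{Exponential equidistribution}\label{s5}

Let $\mathcal N$ be as in Theorem \ref{B} and $\Omega=\pr^{-1}(\mathcal N)$. Below, $i$ ranges over the indices with $K_i\subset\Omega$.

\subsection{Twisted operators}

Fix $\alpha\le\beta$ as in Lemma \ref{coupling}. For a continuous function $F:\Omega\to\mathbb C$ put
$$[F]=\sup_{0<d(x,x')\le\delta_0}\frac{|F(x)-F(x')|}{d(x,x')^\alpha},\qquad\|F\|=\|F\|_\infty+[F].$$
The functions of finite norm form a Banach space. It contains the $\beta$-H\"older functions and embeds compactly in $C^0(\Omega)$. For $|\re z|\le1$ define
$$\LL_zF(x)=\E\big[e^{-z\tau(x,g_1)}F(xg_1)\big].$$
Compare the walks from $x$ and $x'$ by Lemma \ref{coupling}(2). Their times differ by $D(p_n)$, and $|D(p_n)|\le C\sum_{k<n}d_k$. So Lemma \ref{coupling}(1) gives
\begin{equation}\label{DF}
[\LL_z^nF]\le Ce^{C|\re z|n}\big(\vartheta^n[F]+(1+|z|)\|F\|_\infty\big).
\end{equation}
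The family $\LL_z$ is holomorphic. By Hennion's theorem \cite{He}, its essential spectral radius is less than $1$ when $|\re z|$ is small.

\begin{lemma}\label{gap0}
There is $\vartheta_0<1$ such that $\|\LL_0^nF\|_\infty\le\max_i|\int F\,d\nu_i|+C\vartheta_0^n\|F\|$.
\end{lemma}

\begin{proof}
Let $\LL_0F=\omega F$ with $|\omega|=1$ and $F\ne0$. The set where $|F|$ is maximal is invariant under steps, so it contains some $K_i$. There $F(xg)=\omega F(x)$ for all steps $g$. As $(0,2)=(0,1)^2$, we get $\omega=1$, and $F$ is constant on $K_i$. Thus $\|F\|_\infty=|\int F\,d\nu_i|$. Now $\LL_0$ is quasi-compact and power bounded, so $\LL_0^n$ converges exponentially fast to a projection onto its fixed functions. This projection preserves the integrals against the $\nu_i$.
\end{proof}

Write $b=|\operatorname{Im}z|$ and $\|F\|_b=\|F\|_\infty+[F]/b$.

\begin{proposition}\label{high}
There are $C_0,\eps,a_0>0$ such that, for $b$ large, $|\re z|\le a_0$, $n=\lceil C_0\log b\rceil$ and $\|F\|_b\le1$, we have $\int|\LL_z^nF|\,d\nu_i\le b^{-\eps}$ for all $i$.
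\end{proposition}

\begin{proof}
Fix $K=K_i$ and the objects of Section \ref{s4}. By conjugation we may assume $\operatorname{Im}z=-b$. Put $r=b^{-1/(2M_1)}$, so that $r^N=b^{-2}$. Choose $C_0$ with $e^{-\alpha\gamma_1n}\le b^{-3}$. The factors $e^{C|\re z|n}$ are then at most $b^{C'a_0}$, for a fixed $C'$.

Let $x,x'\in K$ with $\dist(x,x')\le2r$. Outside an event of probability $Cr^c$, Lemma \ref{coupling}(2),(3) and Proposition \ref{model}(3) hold. Then $F(x_n')-F(x_n)=O(b^{-2})$, $D(p_n)=O(r^c)$ and $D(p_n)=\ell+\Psi(v(x,x'))+O(b^{-2})$. Therefore
$$\LL_z^nF(x')=e^{ib\ell}\,\E\Big[e^{-z\tau(x,p_n)}F(x_n)\,e^{i\Psi(b\,v(x,x'))}\Big]+O(b^{C'a_0-c_2}),$$
with $c_2>0$. The variable $W=b^{-C'a_0}e^{-z\tau(x,p_n)}F(x_n)$ satisfies $|W|\le1$ and does not depend on $x'$.

Let $\mathcal B=\{x'\in K:|\LL_z^nF(x')|\ge b^{-\eps_1}\}$. Given $\delta>0$, take $\eps_1$ and $a_0$ so small that Proposition \ref{flat} applies to the vectors $b\,v(x,x')$, for $x'\in\mathcal B$ within $2r$ of $x$. These vectors are covered by $b^\delta$ unit balls. So this part of $\mathcal B$ splits into $b^\delta$ classes, and in each class $\rho\le C/b\le r^{M_1}$ by Proposition \ref{model}(4).

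Cover $K$ by balls of radius $2r$ centered at a maximal $r$-separated set. Divide them into boundedly many families, so that two balls of one family are more than $r$ apart. In this way $\mathcal B$ is a union of $Cb^\delta$ sets satisfying the hypothesis of Proposition \ref{small}. That proposition gives $\nu(\mathcal B)\le Cb^{\delta-c_3}$, with $c_3>0$ independent of $\delta$. We take $\delta=c_3/2$, and then decrease $a_0$ so that $C'a_0\le c_3/4$.
\end{proof}

\begin{proposition}\label{res}
For some $a_0>0$, the operator $(1-\LL_z)^{-1}$ is meromorphic near the strip $|\re z|\le a_0$, has no pole in it other than $0$, and has norm at most $b^2$ for large $b$.
\end{proposition}

\begin{proof}
Let $F,n$ be as in Proposition \ref{high}, and choose $n'=O(\log b)$ with $\max(\vartheta,\vartheta_0)^{n'}\le b^{-3}$. We decrease $a_0$ as needed. By \eqref{DF}, $\|\LL_z^nF\|\le b^2$. Lemma \ref{gap0}, applied to $|\LL_z^nF|$, gives $\|\LL_z^{n+n'}F\|_\infty\le b^{-\eps/2}$. Then \eqref{DF} gives $\|\LL_z^{n+2n'}F\|_b\le1/2$. The Neumann series yields the bound for large $b$, and the analytic Fredholm theorem yields meromorphy.

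It remains to exclude $\LL_zF=F$ with $z\ne0$ imaginary and $\|F\|_\infty=1$. As in Lemma \ref{gap0}, on some $K_i$ we would have $|F|=1$ and $e^{-z\tau(x,g)}F(xg)=F(x)$ for all steps. Then $|\LL_{kz}^n(F^k)|=1$ on $K_i$ for all $k,n$, while $\|F^k\|_{kb}$ stays bounded. This contradicts Proposition \ref{high} for large $k$.
\end{proof}

\subsection{Proof of the theorems}

\paragraph{Averages on unstable curves --} For smooth $f$ and $x\in\Omega$ put $U_tf(x)=\E f(G_t\Phi_x(s_\infty))$. By \eqref{aff},
$$U_tf(x)=\E\big[U_{t-\tau(x,g_1)}f(xg_1)\big]\qquad(t\in\R).$$
So for $\re z>0$ the Laplace transform $\widehat U_zf=\int_0^\infty e^{-zt}U_tf\,dt$ is the unique bounded solution of
$$\widehat U_zf=\LL_z\widehat U_zf+\mathcal R_zf,\qquad\mathcal R_zf(x)=\E\int_0^{\tau(x,g_1)}e^{-zt}\,U_{t-\tau(x,g_1)}f(xg_1)\,dt .$$
Only bounded times occur in $\mathcal R_z$. Thus $\mathcal R_zf$ is holomorphic in $z$, and $\|\mathcal R_zf\|\le C(1+|z|)\|f\|_{C^1}$ in the strip. By Proposition \ref{res}, $\widehat U_zf$ extends to the strip, with no pole other than $0$, and it is $O(b^3\|f\|_{C^1})$ for large $b$.

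Let $X$ generate the flow. The difference between $U_tf$ and its Taylor polynomial of degree $4$ at $t=0$ has Laplace transform $z^{-5}\widehat U_z(X^5f)$, which is integrable on vertical lines. We invert the transform and move the line of integration to $\re z=-a_0$. This shows that $U_tf(x)$ is a polynomial in $t$ plus $O(e^{-a_0t}\|f\|_{C^6})$. Since $U_tf$ is bounded, the polynomial is constant. So, uniformly in $x\in\Omega$,
\begin{equation}\label{U}
U_tf(x)=\int f\,d\mu_x+O(e^{-a_0t}\|f\|_{C^6})
\end{equation}
for some probability $\mu_x$. It is a limit of images of an absolutely continuous measure on an unstable arc. Hence it is a Gibbs $u$-state, and so a convex combination of the $\mu_i$.

\paragraph{General densities --} Let $w$ and $T$ be H\"older functions on a bounded interval, and consider
\begin{equation}\label{I}
\mathcal I(t)=\int f\big(G_{t+T(s)}\Phi_x(s)\big)\,w(s)\,ds .
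\end{equation}
Let $\delta$ be small and $t'\in[t,2t]$. Translate the variable $s$ by $e^{-\delta t}s_\infty$, average, and use the H\"older continuity of $w$ and $T$. With $p(s)=(s,\delta t)$, formula \eqref{aff} gives
$$\mathcal I(t')=\int U_{t'+T(s)-\tau(x,p(s))}f(xp(s))\,w(s)\,ds+O(e^{-c\delta t}\|f\|_{C^1}).$$
The times which occur here exceed $t/2$ when $t$ is large. By \eqref{U}, $\mathcal I(t')-\mathcal I(t)$ is exponentially small. So $\mathcal I(t)$ converges exponentially fast to a linear combination of the $\int f\,d\mu_i$. The coefficients do not depend on $f$, their sum is $\int w$, and they are nonnegative if $w$ is. The estimate is uniform in $x$ and in bounded sets of $T$, and proportional to the H\"older norm of $w$. Smoothing $f$ at an exponentially small scale extends it to H\"older $f$, with a smaller rate.

\paragraph{Proof of Theorem \ref{B} --} The case of unstable arcs is \eqref{I} with $T=0$. Cut a fiber $\pr^{-1}(z)$ into boundedly many short arcs. Project each of them, along the stable curves of its leaf, to the center-unstable leaf of one of its points. On a negatively curved surface this holonomy is H\"older and has a H\"older Jacobian. So the image of the angle measure has the form \eqref{I}. Corresponding points approach each other exponentially fast under $G_t$, and the theorem follows. \qed

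\paragraph{Proof of Theorem \ref{A} --} Let $\mathcal N$ be the minimal set, so that $\mu$ is the only Gibbs $u$-state on $\Omega$. Take a smooth partition of unity subordinate to charts of $\W^u$ and disintegrate $\mu$. The correlation becomes an average of integrals \eqref{I} with $f=f_1$ and $T=0$, where $w$ has H\"older norm $O(\|f_2\|_\theta)$. Each of them converges exponentially fast to $\int f_1\,d\mu\int w\,ds$. \qed

\paragraph{Proof of Corollary \ref{C} --} Let $L$ be a leaf of an elementary minimal set. Its fundamental group preserves a Busemann function up to additive constants. A commutator therefore preserves each horocycle, and its displacement tends to $0$ towards their center. The injectivity radius of the leaves is bounded below, so the commutator is trivial. Thus $\pi_1(L)$ is abelian, and $L$ is a plane or a cylinder.

In codimension one a minimal set is a compact leaf, an exceptional minimal set, or all of $M$. A compact leaf would carry a transverse invariant measure. By Duminy's theorem \cite{CC}, the semiproper leaves of an exceptional minimal set of a co-oriented $C^2$ foliation of a closed manifold have a Cantor set of ends. Such a set is therefore not elementary. So an elementary minimal set equals $M$, and then its vector field trivializes the oriented plane bundle $T\F$. \qed

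\end{document}
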